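\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Mod}{Mod}
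\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\renewcommand{\epsilon}{\varepsilon}

\title[Smooth monodromy and simultaneous resolution]{Smooth monodromy and simultaneous resolution for minimal surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smoothing of a complex surface singularity has a monodromy in the smooth mapping class group of its Milnor fiber. This has finite order whenever the smoothing can be simultaneously resolved after a finite base change. We prove the converse for all smoothings of rational singularities with reduced fundamental cycle, and in particular of cyclic quotient singularities. It follows that the boundary Dehn twist has infinite order on every Milnor fiber of a cyclic quotient singularity other than the minimal resolution. When the Milnor fiber is simply connected, this gives an exotic Dehn twist along a lens space.
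\end{abstract}

\maketitle

\section{Introduction}

Let $(X,o)$ be a normal complex surface singularity, and let $\cX \to \Delta$ be a smoothing over a disk. A small ball about $o$ cuts out of a nearby fiber a compact $4$-manifold $M$, the {\em Milnor fiber}. The boundaries of the fibers form a bundle over all of $\Delta$, so that transport around $\partial \Delta$ defines a {\em smooth monodromy}
\[
\psi \in \Mod(M) := \pi_0(\Diff(M,\partial M)).
\]

There is a classical mechanism that forces $\psi$ to have finite order. A {\em simultaneous resolution} is a proper map $\widetilde{\cX} \to \cX$, with $\widetilde{\cX}$ smooth over $\Delta$, that resolves the central fiber and is an isomorphism on the others. If one exists after the base change $t \mapsto t^k$, then $\psi^k = 1$ by Ehresmann's theorem. By work of Brieskorn \cite{brieskorn}, this accounts for every smoothing of a rational double point. For a general rational singularity it accounts for just one component of the deformation space, the {\em Artin component} \cite{artin}. There are usually others, the first example being Pinkham's cone over the rational normal quartic \cite{pinkham}.

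This raises the problem of the converse: does finite order of $\psi$ imply the existence of a simultaneous resolution after base change? Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMM1, KLMM2} proved that it does for weighted homogeneous hypersurface singularities, where $\psi$ has infinite order except in the case of rational double points. Their proof uses the circle action on the link, and it requires the intersection form of $M$ to be indefinite.

The Milnor fibers of rational singularities are negative definite, so these results do not address the setting in which the Artin component is defined. Homology is of no help either, since an automorphism of a definite lattice has finite order. Our first main result solves the problem for the {\em minimal} singularities, i.e.\ the rational singularities with reduced fundamental cycle. Their resolution graphs are exactly the trees of rational curves in which every vertex $A$ satisfies $-A^2 \ge \max(2, \operatorname{valence}(A))$.

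\begin{maintheorem}\label{main:resolution}
Let $(X,o)$ be a rational surface singularity with reduced fundamental cycle, for instance a cyclic quotient singularity. For any smoothing $\cX \to \Delta$, the following are equivalent:
\begin{enumerate}
\item the monodromy $\psi$ has finite order in $\Mod(M)$,
\item $\cX \to \Delta$ admits a simultaneous resolution after a finite base change.
\end{enumerate}
If these conditions fail and $M$ is simply connected, then some power of $\psi$ is an exotic diffeomorphism of infinite order.
\end{maintheorem}

Here a diffeomorphism is {\em exotic} if, relative to the boundary, it is isotopic to the identity through homeomorphisms but not through diffeomorphisms. Neither the singularity nor the smoothing in Theorem \ref{main:resolution} is assumed to be weighted homogeneous. We do use that the fundamental cycle is reduced, and we make no claim about the remaining rational singularities.

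Our second result concerns Dehn twists. A circle action on $\partial M$ determines a {\em boundary Dehn twist} in $\Mod(M)$, which is supported on a collar and runs once through the action across it. Orson--Powell \cite[Question 1.2]{OP} asked when twists along $3$-manifolds other than $S^3$ are smoothly nontrivial. The first examples were found by Konno--Mallick--Taniguchi \cite{KMT}. Twists of infinite order were then obtained by Kang--Park--Taniguchi \cite{KPT} on positive definite fillings of Brieskorn homology spheres, and in \cite{KLMM1,KLMM2} on indefinite symplectic fillings; see \cite{konno} for a survey. We treat the lens space $L(n,a)$, viewed as the link of the cyclic quotient singularity $\frac1n(1,a)$, with the circle action induced by scalar multiplication on $\C^2$.

\begin{maintheorem}\label{main:lens}
Let $M$ be a Milnor fiber of the singularity $\frac1n(1,a)$ that is not diffeomorphic to the minimal resolution. Then the boundary Dehn twist has infinite order in $\Mod(M)$. If $M$ is simply connected, as is automatic for $n$ squarefree, then every nonzero power of the twist is exotic.
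\end{maintheorem}

The exception is necessary: the circle action extends over the minimal resolution, and the twist is trivial there. By Lisca \cite{lisca} and N\'emethi--Popescu-Pampu \cite{NPP}, every minimal symplectic filling of the standard contact structure on $L(n,a)$ is diffeomorphic to a Milnor fiber.

The proof of Theorem \ref{main:resolution} begins with the theory of de Jong--van Straten \cite{dJvS}, which encodes a smoothing by a family of plane curves and of points on them. If $\psi$ is trivial, the family of blown-up planes closes up to a smooth bundle over $S^2$ with definite fiber. A theorem of Baraglia \cite{baraglia1, baraglia2} then forces certain characteristic numbers to vanish. We show that these numbers are concentrated in the central fiber, where they equal the orders of contact of pairs of colliding points. The principle of localizing a characteristic number that vanishes on smooth families is familiar from Meyer functions and local signatures, as in Kuno's work on plane curves \cite{kuno}.

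\para{A remark on conventions} Curves and surfaces are complex. We write $B \subset \C^2$ for a small closed ball about the origin, with coordinates $(x,y)$, and $\Delta$ for a much smaller closed disk, with coordinate $t$. We shrink $\Delta$ when convenient. A base change of degree $k$ replaces $\psi$ by $\psi^k$, and so affects neither condition of Theorem \ref{main:resolution}.

We use the language of infinitely near points. Such a point {\em lies on} a curve if it belongs to the appropriate strict transform. Its {\em predecessors} are the points that must be blown up in order to create it. If a point lies on a curve, so do its predecessors.

\para{Organization} Section \ref{section:definite} recalls Baraglia's theorem, which is the only input from gauge theory. Section \ref{section:curves} describes smoothings in terms of plane curves. Theorem \ref{main:resolution} is proved in Section \ref{section:thmA}, and Theorem \ref{main:lens} in Section \ref{section:thmB}.

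\section{Families of definite $4$-manifolds}\label{section:definite}

We need the following special case of Baraglia's constraints on smooth families.

\begin{theorem}[Baraglia \cite{baraglia1,baraglia2}]\label{theorem:baraglia}
Let $\overline E \to S^2$ be a smooth oriented bundle whose fiber is a closed connected $4$-manifold with $b_1 = b^+ = 0$. Suppose the vertical tangent bundle is given a spin$^c$ structure whose first Chern class $c$ satisfies $c^2 = -b_2$ on the fiber. Then the family of Dirac operators has $c_1(\ind D) = 0$. Equivalently, if $p_1$ denotes the vertical Pontryagin class, then
\[
\pair{c^3 - p_1 c, [\overline E]} = 0.
\]
\end{theorem}

For the reader's convenience we recall the reason. The family Bauer--Furuta map is an $S^1$-equivariant map of sphere bundles, and it has degree $\pm 1$ on the fixed sets because $b^+ = 0$. If $V, V'$ are the complex parts of its source and target, it follows that the equivariant Euler class of $V$ divides that of $V'$. The difference $V - V' = \ind D$ has rank $(c^2 + b_2)/8 = 0$, so the two Euler classes agree. The second formulation comes from the families index theorem, which gives $c_1(\ind D) = (c^3 - p_1c)/48$.

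Now let $N = B^4 \# k\, \CPbar$, and let $e_1, \dots, e_k \in H^2(N,\partial N)$ be the standard basis, so that $e_p e_q = -\delta_{pq}$. Let $E \to S^2$ be a smooth bundle with fiber $N$ whose boundary is the trivial bundle $S^3 \times S^2$. Since $H^0(N,\partial N) = H^1(N,\partial N) = 0$, restriction to a fiber is an isomorphism
\[
H^2(E,\partial E) \cong H^2(N, \partial N).
\]
We use it to regard each $e_p$ as a class on $E$, and we identify a product of three such classes with its value on $[E,\partial E]$.

\begin{corollary}\label{corollary:linear}
Let $G$ be a compact oriented $4$-manifold and $f: (G,\partial G) \to (E, \partial E)$ a continuous map. Suppose that the class in $H^2(E)$ dual to $f_*[G,\partial G]$ restricts on a fiber to $-\sum_r m_r e_r$. Then for $p \ne q$,
\[
\pair{f^*(e_p e_q), [G,\partial G]} = -m_p\, e_p^2 e_q - m_q\, e_p e_q^2.
\]
\end{corollary}

\begin{proof}
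Set $\overline E = E \cup (B^4 \times S^2)$, and extend each $e_r$ by zero. For any choice of signs $\epsilon_r = \pm 1$, the class $c = \sum_r \epsilon_r e_r$ reduces mod $2$ to the vertical Stiefel--Whitney class $w_2$. Indeed, the two agree on a fiber and on the section $\{0\} \times S^2$, and together these detect $H^2(\overline E;\Z/2\Z)$. By Theorem \ref{theorem:baraglia}, the number $c^3 - p_1 c$ vanishes for all choices of signs. Expand it in the squarefree monomials in the $\epsilon_r$, which are linearly independent as functions on $\{\pm 1\}^k$. The coefficient of $\epsilon_p \epsilon_q \epsilon_r$ is $6\, e_p e_q e_r$. Thus
\begin{equation}\label{equation:triple}
e_p e_q e_r = 0 \qquad \text{for } p,q,r \text{ distinct}.
\end{equation}

The class dual to $f_*[G,\partial G]$ has the form $-\sum_r m_r e_r + u$, with $u$ pulled back from $S^2$. Since $e_p e_q$ vanishes on a fiber, $e_p e_q u = 0$. The claim now follows from \eqref{equation:triple}.
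\end{proof}

\section{Smoothings and plane curves}\label{section:curves}

In this section and the next, $(X,o)$ is a rational singularity with reduced fundamental cycle and $\cX \to \Delta$ is a smoothing.

\subsection{The model of de Jong--van Straten}
The singularity $X$ is {\em sandwiched}: it occurs on a surface birational to the plane. We use this in the following form.

\begin{proposition}[Spivakovsky \cite{spivakovsky}, de Jong--van Straten \cite{dJvS}]\label{prop:model}
There is a normal surface $Z_0$ and a proper map $\pi_0: Z_0 \to B$, an isomorphism over $B \setminus \{0\}$, with the following properties.
\begin{enumerate}
\item $Z_0$ has a unique singular point $o$, and $(Z_0,o) \cong (X,o)$.
\item Let $F_1, \dots, F_m$ be the components of $\pi_0^{-1}(0)$. A smooth curve germ transverse to $F_i$ at a general point is mapped isomorphically onto a smooth germ in $B$.
\item The deformation $\cX \to \Delta$ is the germ at $o$ of a flat deformation $\cZ \to \Delta$ of $Z_0$, and $\pi_0$ extends to a proper bimeromorphic map $\pi: \cZ \to B \times \Delta$ over $\Delta$.
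\end{enumerate}
\end{proposition}

Briefly, one attaches $(-1)$-curves to the minimal resolution of $X$ until the whole configuration contracts to a smooth point, and the $F_i$ are the images of the added curves. When the fundamental cycle is reduced, this can be done so that no node of an exceptional divisor is ever blown up, which gives (2). The extension in (3) is unobstructed because coherent sheaves on $Z_0$ have no $H^2$, and it blows down because $R^1\pi_{0*}\cO = 0$.

For each $i$, choose a germ as in (2), and extend it to a germ of a surface $\cC_i \subset \cZ$ that is smooth over $\Delta$. If the coordinate $x$ is chosen generically, then $(x,t)$ are coordinates on $\cC_i$, and $\pi$ identifies $\cC_i$ with the graph
\[
y = \phi_i(x,t)
\]
of a holomorphic function. After shrinking $B$ and $\Delta$, the $\cC_i$ are pairwise disjoint divisors in $\cZ$ that avoid $o$, and each is a trivial bundle of disks over $\Delta$, transverse to $\partial B \times \Delta$. The divisor
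\[
\cC = \cC_1 + \dots + \cC_m
\]
has degree one on every $F_i$. Since ampleness is an open condition, we may assume that $\cC$ is $\pi$-ample. We write $C_i$ for the plane curve $y = \phi_i(x,t)$, the value of $t$ being understood.

For $t \ne 0$ the fiber $Z_t$ is smooth. It is therefore the blowup of $B$ in a finite set $K_t$ of points, possibly infinitely near. The curves $\cC_i \cap Z_t$ are the strict transforms of the $C_i$. They are disjoint, so every point, ordinary or infinitely near, that lies on two of the $C_i$ belongs to $K_t$.

\begin{lemma}\label{lemma:cluster}
After a finite base change, the sets $K_t$ for $t \ne 0$ can be identified with a fixed set $K$ in such a way that the following hold for every $p \in K$.
\begin{enumerate}
\item The predecessors of $p$ and the set
\[
S(p) := \{ i : p \text{ lies on } C_i\}
\]
do not depend on $t$, and $S(p)$ is nonempty.
\item The $x$-coordinate $x_p(t)$ of the image of $p$ in $B$ is holomorphic on $\Delta$, and $x_p(0) = 0$.
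\end{enumerate}
\end{lemma}

\begin{proof}
By ampleness, the irreducible exceptional curve in $Z_t$ associated to $p \in K_t$ meets $\cC$. Hence $p$ lies on some $C_i$.

Let $h_i(x,t)$ be the restriction to $\cC_i$ of the Jacobian determinant of $\pi$, which is defined up to a unit. The Jacobian divisor of $Z_t \to B$ is the sum of the total transforms of the exceptional curves. As $C_i$ is smooth, the order of vanishing of $h_i(\cdot,t)$ at $x = z$ is therefore the number of points of $K_t$ on $C_i$ with $x$-coordinate $z$. These form an initial segment of the sequence of points on $C_i$ over $z$.

The function $h_i(\cdot,0)$ vanishes only at $x = 0$. By the theorems of Weierstrass and Puiseux, after a base change each $h_i$ is a unit times a product of factors $x - z(t)$, with $z$ holomorphic and $z(0) = 0$. Shrink $\Delta$ so that any two of these finitely many functions $z$ either coincide or differ at every $t \ne 0$. Shrink it further so that the order of vanishing of each $\phi_i - \phi_j$ at $x = z(t)$ is constant for $t \ne 0$. The $\ell^{th}$ point on $C_i$ over $z(t)$ equals the $\ell^{th}$ point on $C_j$ over $z(t)$ exactly when this order is at least $\ell$. This describes $K_t$ independently of $t$.
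\end{proof}

We assume from now on that this base change has been made.

\subsection{Smooth models}
The family $\cZ$ has a singular central fiber, but there are other ways of filling in the family over $\Delta \setminus \{0\}$. Call a total ordering of $K$ {\em admissible} if every point comes after its predecessors.

Given an admissible ordering, we blow up $B \times \Delta$ along one section for each point of $K$, in that order. When the turn of $p$ arrives, it defines a section of the current threefold over $\Delta \setminus \{0\}$. This section extends across $t = 0$. Indeed, for $i \in S(p)$, the graph of $\phi_i$ lifts meromorphically to the current threefold, and the section is the restriction of the lift to the curve $x = x_p(t)$. The result of all the blowups is a family
\[
\cY \to \Delta
\]
that is smooth over all of $\Delta$, and that is identified with $\cZ$ away from the preimages of the origin of $B \times \Delta$. We call $\cY$ the {\em smooth model} associated to the ordering. Let $\cE_p \subset \cY$ denote the total transform of the exceptional divisor of $p$.

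\begin{lemma}\label{lemma:ideal}
Suppose that the first $s$ points $p_1, \dots, p_s$ of an admissible ordering all lie on $C_i$, and set $g_s = (x - x_{p_1}(t)) \cdots (x - x_{p_s}(t))$. Then
\[
(y - \phi_i,\ g_s)\, \cO_{\cY} = \cO_{\cY}(-\cE_{p_1} - \dots - \cE_{p_s}).
\]
\end{lemma}

\begin{proof}
Change coordinates so that $\phi_i = 0$. We show by induction that the formula holds after the first $s$ blowups. We show at the same time that $(x, y/g_s, t)$ are coordinates on the open set $U_s$ where $g_s$ generates the ideal, and that the strict transform of $\{y = 0\}$ is the subset $\{y/g_s = 0\}$ of $U_s$. For $s = 0$ there is nothing to prove.

The next center is contained in $U_s$, where its ideal is $(y/g_s,\ x - x_{p_{s+1}})$. On $U_s$ we have
\[
(y, g_{s+1}) = g_s \cdot (y/g_s,\ x - x_{p_{s+1}}).
\]
At points outside $U_s$, both $(y,g_s)$ and $(y,g_{s+1})$ are generated by $y$. So $(y,g_{s+1})$ is the product of $(y,g_s)$ with the ideal of the center, which gives the formula for $s+1$. The remaining assertions describe one of the two standard charts of the blowup.
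\end{proof}

\section{Theorem \ref{main:resolution}: finite order via nested incidences}\label{section:thmA}

The link between the two conditions of Theorem \ref{main:resolution} is the following combinatorial property.

\begin{definition}
The configuration $K$ is {\em nested} if for all $p,q \in K$, the sets $S(p)$ and $S(q)$ are either disjoint or contained one in the other.
\end{definition}

For example, three lines forming a triangle, with the three vertices blown up, are not nested. Shrinking the triangle to a point gives Pinkham's smoothing of the cone over the rational normal quartic. In the planar Lefschetz fibrations of Plamenevskaya--Starkston \cite{PS}, the set $S(p)$ records the holes enclosed by a vanishing cycle, and nestedness is the homological counterpart of disjointness of the vanishing cycles.

\subsection{An obstruction to smooth triviality}

Here we prove the following.

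\begin{proposition}\label{prop:nested}
If $\psi$ has finite order, then $K$ is nested.
\end{proposition}

After a further base change we may assume that $\psi = 1$.

\para{Closing up the family} Let $U \subset \cZ$ be the Milnor neighborhood of $o$, chosen to be disjoint from $\cC$. The complement of the interior of $U$ is a smooth proper family of manifolds with boundary over $\Delta$. By Ehresmann's theorem it has a smooth trivialization, which we choose to preserve each $\cC_i$. Because $\psi = 1$, over $\partial \Delta$ this trivialization extends across the Milnor fibers. We obtain a diffeomorphism of bundles
\[
\cZ|_{\partial \Delta} \cong N \times \partial \Delta,
\]
where $N$ is a fixed smooth fiber $Z_t$. It carries $\cC_i|_{\partial \Delta}$ to $D_i \times \partial \Delta$, where $D_i$ is the disk $\cC_i \cap N$.

Let $\cY$ be any smooth model. It agrees with $\cZ$ over $\partial \Delta$, so using a second disk $\Delta'$ we can form
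\[
E := \cY \cup (N \times \Delta').
\]
This is a smooth bundle over $S^2$, with fiber $N \cong B^4 \# |K|\, \CPbar$. Its boundary is a trivial bundle, since the trivialization used for gluing extends over $\Delta$ along $\partial B \times \Delta$. We are thus in the setting of Section \ref{section:definite}. For $p \in K$, let $e_p \in H^2(E, \partial E)$ be the class that restricts on $N$ to the dual of $\cE_p \cap N$. Restriction from $\cY$ to a fiber is an isomorphism on $H^2$, and hence
\begin{equation}\label{equation:chern}
e_p|_{\cY} = c_1(\cO_{\cY}(\cE_p)).
\end{equation}

The surfaces $\cC_i$ close up as well. The map $\cC_i \dashrightarrow \cY$ is holomorphic except possibly at the point $(x,t) = (0,0)$. Choose a sequence of blowups $\widehat{\cC}_i \to \cC_i$ over that point that makes it holomorphic, and set
\[
G_i := \widehat{\cC}_i \cup (D_i \times \Delta').
\]
This comes with a map $f_i: (G_i, \partial G_i) \to (E, \partial E)$. For distinct $p, q \in K$, define
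\[
I_i(p,q) := \pair{f_i^*(e_p e_q), [G_i, \partial G_i]}.
\]

The disk $D_i$ has intersection number $1$ with $\cE_r$ if $i \in S(r)$, and $0$ otherwise. So the dual class of $f_i$ restricts on $N$ to $-\sum_{r\,:\, i \in S(r)} e_r$. Corollary \ref{corollary:linear} now gives the following.

\begin{lemma}\label{lemma:additive}
Suppose that $p$ lies on $C_1$ and $C_3$ but not on $C_2$, and that $q$ lies on $C_2$ and $C_3$ but not on $C_1$. Then
\[
I_3(p,q) = I_1(p,q) + I_2(p,q).
\]
\end{lemma}

\begin{proof}
The numbers $I_1(p,q)$, $I_2(p,q)$, $I_3(p,q)$ are equal to $-e_p^2e_q$, $-e_pe_q^2$, and $-e_p^2e_q - e_pe_q^2$, respectively.
\end{proof}

The bundle $E$ depends on an isotopy about which we know nothing. Nevertheless, the numbers $I_i(p,q)$ can be read off from the central fiber.

\begin{lemma}\label{lemma:local}
Let $\eta_1, \eta_2, \dots$ be the total transforms of the exceptional curves of $\widehat{\cC}_i \to \cC_i$. Then
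\[
I_i(p,q) = -\sum_k\, (f_i^*\cE_p \cdot \eta_k)\,(f_i^*\cE_q \cdot \eta_k).
\]
\end{lemma}

\begin{proof}
The manifold $G_i$ is a blowup of $\cC_i \cup (D_i \times \Delta') \cong D^2 \times S^2$. Hence $H^2(G_i,\partial G_i)$ is the orthogonal direct sum of $H^2(D^2 \times S^2, \partial D^2 \times S^2)$ and the span of the classes dual to the $\eta_k$. The cup product vanishes on the first summand, while $\eta_k \cdot \eta_l = -\delta_{kl}$. Thus any two classes $u,v \in H^2(G_i,\partial G_i)$ have product $-\sum_k \pair{u,\eta_k}\pair{v,\eta_k}$. The curves $\eta_k$ map into $\cY$, so the claim follows from \eqref{equation:chern}.
\end{proof}

\para{Computing the obstruction} We evaluate these numbers on a well-chosen smooth model.

\begin{proof}[Proof of Proposition \ref{prop:nested}]
Suppose that $K$ is not nested. After renumbering the curves, there are points $p,q \in K$ satisfying the hypothesis of Lemma \ref{lemma:additive}. Replace $p$ by the earliest point, among $p$ and its predecessors, that does not lie on $C_2$. Likewise replace $q$ by the earliest point, among $q$ and its predecessors, that does not lie on $C_1$. The hypothesis continues to hold. Moreover, if $R$ denotes the set of all predecessors of $p$ or $q$, then every point of $R$ now lies on all three of $C_1, C_2, C_3$.

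Both $p$ and $q$ lie on the graph $C_3$. If $x_p$ and $x_q$ were the same function, one of the two points would be a predecessor of the other, and one of $S(p), S(q)$ would contain the other. This is not so. Therefore $\xi := x_q - x_p$ is not identically zero, and Lemma \ref{lemma:cluster} shows that
\[
d := \ord_{t = 0}\, \xi(t) \ge 1.
\]

Choose an admissible ordering that begins with $R$, followed by $p$ and then by $q$, and carry out the construction above with the associated model $\cY$. Replace $y$ by $y - \phi_3(x,t)$ and then $x$ by $x - x_p(t)$, so that $\phi_3 = 0$, $x_p = 0$ and $x_q = \xi$. Set
\[
g = \prod_{r \in R}(x - x_r(t)), \qquad \cD = \sum_{r \in R} \cE_r.
\]
By Lemma \ref{lemma:ideal}, the ideals
\[
J_0 = (y,\ g), \qquad J_1 = (y,\ g x), \qquad J_2 = (y,\ g x (x - \xi))
\]
cut out on $\cY$ the divisors $\cD$, $\cD + \cE_p$, and $\cD + \cE_p + \cE_q$, respectively. We can therefore find the pullbacks of these divisors to $\widehat{\cC}_i$ by substituting $y = \phi_i(x,t)$. Observe that the divisor of a function on $\cC_i$ has degree zero on every $\eta_k$.

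The curves $C_1$ and $C_3$ both pass through $p$ and through all points of $R$. So for $i = 1,3$, the function $\phi_i$ is divisible by $gx$, and $J_0$ and $J_1$ restrict on $\cC_i$ to the principal ideals $(g)$ and $(gx)$. It follows that $f_i^*\cE_p \cdot \eta_k = 0$ for all $k$. By Lemma \ref{lemma:local},
\begin{equation}\label{equation:zero}
I_1(p,q) = I_3(p,q) = 0.
\end{equation}

The curve $C_2$ passes through $q$ and through all points of $R$, so
\[
\phi_2 = g\,(x - \xi)\,\beta
\]
for some holomorphic function $\beta(x,t)$. Since $p$ does not lie on $C_2$, the function $\beta(0,t)$ is not identically zero. Let $b \ge 0$ be its order at $t = 0$. Near the origin of $\cC_2$, the three ideals restrict to
\begin{align*}
J_0|_{\cC_2} &= (g),\\
J_1|_{\cC_2} &= g \cdot (x,\ (x-\xi)\beta) = g \cdot (x,\ t^{b+d}),\\
J_2|_{\cC_2} &= g\,(x - \xi) \cdot (x,\ \beta) = g\,(x-\xi) \cdot (x,\ t^{b}).
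\end{align*}
The base points of the ideal $(x,t^s)$ are the first $s$ points on the curve $x = 0$ over the origin, each with multiplicity one. As $J_1$ becomes invertible on $\widehat{\cC}_2$, the first $b+d$ of these points are among those blown up. Number the $\eta_k$ so that they correspond to $\eta_1, \dots, \eta_{b+d}$. Then, modulo divisors of functions on $\cC_2$,
\[
f_2^*\cE_p \equiv \eta_1 + \dots + \eta_{b+d}, \qquad f_2^*(\cE_p + \cE_q) \equiv \eta_1 + \dots + \eta_b,
\]
and so $f_2^*\cE_q \equiv -(\eta_{b+1} + \dots + \eta_{b+d})$. Lemma \ref{lemma:local} gives
\begin{equation}\label{equation:d}
I_2(p,q) = d.
\end{equation}
Substituting \eqref{equation:zero} and \eqref{equation:d} into Lemma \ref{lemma:additive} yields $d = 0$, a contradiction.
\end{proof}

\begin{remark}
A topological isotopy from $\psi$ to the identity would be enough to construct $E$ and to obtain \eqref{equation:zero} and \eqref{equation:d}. Smoothness of the isotopy is used only through \eqref{equation:triple}.
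\end{remark}

\subsection{Constructing the resolution}

\begin{proposition}\label{prop:resolve}
If $K$ is nested, then $\cX \to \Delta$ has a simultaneous resolution.
\end{proposition}

\begin{proof}
Order $K$ by decreasing $|S(p)|$, breaking ties by increasing number of predecessors. This ordering is admissible. Let $\cY$ be the associated smooth model.

We claim that at each stage in the construction of $\cY$, the strict transform of the graph of $\phi_j$ maps isomorphically to that graph, for every $j$. Assume that this holds just before the section $p$ is blown up. If $j \in S(p)$, the section is a smooth curve in the $j^{th}$ strict transform, which is therefore unchanged by the blowup. Suppose that $j \notin S(p)$, and choose $i \in S(p)$. Any point $q$ common to $C_i$ and $C_j$ belongs to $K$. The set $S(q)$ meets $S(p)$ and is not contained in it, so by nestedness it strictly contains $S(p)$. Hence $q$ has already been blown up. The $i^{th}$ and $j^{th}$ strict transforms are thus disjoint over $t \ne 0$. Over $t = 0$ they are distinct irreducible curves by the inductive hypothesis, so their total intersection is finite. Two divisors in a smooth threefold with finite intersection are disjoint. The section $p$ lies in the $i^{th}$ strict transform, so it misses the $j^{th}$. This proves the claim.

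Let $\cC' \subset \cY$ be the sum of the final strict transforms. By the claim, it contains no curve that is contracted in $B \times \Delta$. Hence $\cC'$ is nef over $B \times \Delta$.

Let $\Gamma$ be the normalization of the graph of $\cY \dashrightarrow \cZ$, with projections $u: \Gamma \to \cY$ and $v: \Gamma \to \cZ$. The spaces $\cY$ and $\cZ$ are identified away from their fibers over the origin of $B \times \Delta$, and this identification matches $\cC'$ with $\cC$. Both of these fibers are curves. So the divisor
\[
\Theta := u^*\cC' - v^*\cC
\]
is exceptional for both $u$ and $v$. It is $v$-nef, and its negative is $u$-nef. The negativity lemma \cite[Lemma 3.39]{KM} states that an exceptional divisor which is relatively nef has no positive coefficients. Applying it to both maps gives $\Theta = 0$.

If a curve in $\Gamma$ were contracted by $u$, it would then have degree zero against $v^*\cC$. Since $\cC$ is $\pi$-ample, the curve would be contracted by $v$ as well. This is impossible, because $\Gamma \to \cY \times \cZ$ is finite. Thus $u$ is finite and bimeromorphic, and as $\cY$ is smooth, $u$ is an isomorphism.

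We obtain a proper holomorphic map $\cY \to \cZ$. It is an isomorphism over $t \ne 0$, and on central fibers it is a bimeromorphic map from a smooth surface. Its restriction over a neighborhood of $o$ is a simultaneous resolution of $\cX$.
\end{proof}

\subsection{Completing the proof}
We use the following consequence of \cite[Theorem A]{OP}.

\begin{theorem}[Orson--Powell]\label{theorem:OP}
Let $M$ be a compact, simply connected $4$-manifold whose boundary is a rational homology sphere. A homeomorphism of $M$ that fixes $\partial M$ pointwise and acts trivially on $H_2(M;\Z)$ is topologically isotopic to the identity relative to $\partial M$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main:resolution}]
Propositions \ref{prop:nested} and \ref{prop:resolve} show that (1) implies (2). Conversely, a simultaneous resolution after a base change of degree $k$ extends the pulled-back Milnor fibration to a smooth bundle over the disk, compatibly with the boundary. Hence $\psi^k = 1$.

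The link of a rational singularity is a rational homology sphere, so the intersection form of $M$ is rationally nondegenerate. It is negative definite, since $M$ embeds in the blown-up ball $Z_t$. If $M$ is simply connected, then $H_2(M;\Z)$ is a definite lattice, and some positive power of $\psi$ acts trivially on it. By Theorem \ref{theorem:OP}, that power is topologically isotopic to the identity. When (1) fails, it has infinite order in $\Mod(M)$.
\end{proof}

\section{Theorem \ref{main:lens}: Dehn twists along lens spaces}\label{section:thmB}

Let $X$ be the cyclic quotient singularity $\frac1n(1,a)$. Its resolution graph is a chain of curves of self-intersection at most $-2$, so Theorem \ref{main:resolution} applies. It remains to realize the boundary twist as a monodromy.

\begin{lemma}\label{lemma:equivariant}
Let $M$ be a Milnor fiber of $X$. There is a smoothing of $X$ with Milnor fiber $M$ whose monodromy is the boundary Dehn twist or its inverse.
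\end{lemma}

\begin{proof}
The scalar action of $\C^*$ on $X$ extends to the semiuniversal deformation \cite{pinkham}. In Riemenschneider's description of the first-order deformations of $X$ \cite{riemenschneider}, the equations are perturbed only by terms of lower degree. Hence all coordinates on the base have positive weight, and the closure of every orbit in the base contains the origin.

The Milnor fiber, together with the identification of its boundary with the link, depends only on the irreducible component of the base containing the smoothing. Let $s$ be a general point of a component giving $M$, and pull back the semiuniversal family along $t \mapsto t \cdot s$. This is a smoothing with Milnor fiber $M$. Its total space has a circle action that extends the given one on $X$ and covers the standard rotation of $\Delta$.

Choose an invariant Milnor neighborhood. Transporting the fiber around $\partial \Delta$ by the circle action gives the identity as return map. On the boundary of the fiber, this transport differs from the one given by a trivialization over $\Delta$ by a loop in $\Diff(\partial M)$. Letting the radius of the circle of transport tend to zero shows that this loop is homotopic to the circle action on the link. Correcting for it in a collar produces the boundary twist, up to inversion.
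\end{proof}

\begin{proof}[Proof of Theorem \ref{main:lens}]
Suppose that the boundary twist of $M$ has finite order. By Theorem \ref{main:resolution}, the smoothing of Lemma \ref{lemma:equivariant} has a simultaneous resolution after base change. So $M$ is diffeomorphic to a resolution of $X$. This resolution is minimal, because a $(-1)$-curve would deform to a compact curve in the nearby fibers, which are Stein. This proves the first assertion.

The twist is supported in a collar, and so acts trivially on $H_2(M;\Z)$. If $M$ is simply connected, the twist is therefore topologically trivial by Theorem \ref{theorem:OP}, and its nonzero powers are exotic.

Finally, $M$ is a Stein domain, so it is obtained from its boundary by attaching handles of index at least two. Hence $\pi_1(M)$ is a quotient of $\Z/n\Z$, say of order $k$. Consider the exact sequence
\[
0 \to H_2(M) \to H^2(M) \to H_1(\partial M) \to H_1(M) \to 0.
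\]
The group $H_2(M)$ is free, and the torsion subgroup of $H^2(M)$ has order $k$. Thus $k^2$ divides $n$. If $n$ is squarefree, then $M$ is simply connected.
\end{proof}

\begin{remark}
For $a \ge 2$, the singularity $\frac{1}{4a-1}(1,a)$ is resolved by a chain of two curves, of self-intersection $-4$ and $-a$. Contracting the first and taking a $\mathbb{Q}$-Gorenstein smoothing of the result gives a smoothing component with $b_2(M) = 1$ \cite{KSB}. So whenever $4a - 1$ is squarefree, Theorem \ref{main:lens} provides a simply connected Stein domain with $b_2 = 1$ whose Dehn twist along $L(4a-1,a)$ is exotic and of infinite order. The first instance is $L(7,2)$.
\end{remark}

\end{document}
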